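# Doubly exponential bounds for k-monotone interpolation and the higher-order Erdős–Szekeres problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $k$, any $2^{2^{n^{O(k)}}}$ points in the plane with distinct $x$-coordinates include $n$ points on the graph of a smooth function whose $k$th derivative has constant sign. This answers a question of Cibulka, Matoušek and Paták, who proved a Ramsey theorem of this kind for $k=3$. It also lowers the bound on the higher-order Erdős–Szekeres numbers of Eliáš and Matoušek from a tower of height $k$ to a double exponential. We show that the exponent of $n$ must grow linearly with $k$. Finally, we prove that $k$-monotone interpolability is non-local for every $k\ge3$.

## 1. Introduction

All planar point sets are finite and have distinct $x$-coordinates. We regard such a set as the graph of a function $f\colon X\to\mathbb R$, and write $[K]f$ for the divided difference of $f$ at the nodes $K$.

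A function $\mathbb R\to\mathbb R$ is *$k$-monotone* if its $(k-2)$nd derivative exists and is convex. A point set is *$k$-monotone interpolable* if it lies on the graph of such a function. We study two Ramsey functions.

- $N_k(n)$ is the least $N$, if there is one, such that every $N$-point set has an $n$-point subset that is $k$-monotone interpolable, possibly after reflection in the $x$-axis.
- $\mathrm{ES}_k(n)$ is the least $N$ such that every $N$-point set with nonzero $k$th divided differences has a *$k$th-order monotone* $n$-point subset, meaning one whose $k$th divided differences all have the same sign.

The $k$th divided differences of a $k$-monotone function are nonnegative, so $\mathrm{ES}_k(n)\le N_k(n)$.

### Previous results

Cibulka, Matoušek and Paták [CMP] proved that $N_3(n)$ is finite, using Ramsey's theorem for 4-tuples and then for 5-tuples. They asked for its order of magnitude, and whether $N_k(n)$ is finite for $k\ge4$. They also constructed arbitrarily large minimal non-interpolable sets for $k=3$. They noted that this construction extends to odd $k$, and left even $k$ open.

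Eliáš and Matoušek [EM] proved
$$\mathrm{ES}_3(n)=2^{2^{\Theta(n)}},\qquad \mathrm{ES}_k(n)\le \mathrm{twr}_k(O(n)),$$
where $\mathrm{twr}_1(x)=x$ and $\mathrm{twr}_{i+1}(x)=2^{\mathrm{twr}_i(x)}$. Their Problem 1 asks whether $\mathrm{twr}_k(\Theta(n))$ is the true order for $k\ge4$. Their Problem 5 asks for a Ramsey theorem for graphs of functions with positive $k$th derivative.

To my knowledge these bounds have not been improved; see the recent account of Chen and Pohoata [CP]. For the abstract "monotone colorings" that generalize signs of divided differences, Balko [B] showed that the tower of height $k$ is correct. The semialgebraic Ramsey bounds of bounded tower height in [BM] and [AT] require, respectively, dimension one and bounded degree. Here the dimension is two and the degree grows with $k$.

### New results

Throughout, $k\ge3$ is fixed and $n\ge2$. Constants, including those denoted by $C$, depend only on $k$ and may change from line to line.

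**Theorem 1.** *Let $E_k(n)=n^{k/2}$ for even $k$, and $E_k(n)=n^{(k-1)/2}\log n$ for odd $k$. Every set of at least $2^{2^{CE_k(n)}}$ points contains $n$ points on the graph of a $C^\infty$ function $\mathbb R\to\mathbb R$ whose $k$th derivative is either identically zero or nowhere zero. In particular,*
$$\mathrm{ES}_k(n)\le N_k(n)\le 2^{2^{CE_k(n)}}.$$

**Theorem 2.** *We have* $\displaystyle \mathrm{ES}_k(n)\ge 2^{2^{\Omega(n^{\lfloor (k+1)/4\rfloor})}}$.

Thus both functions are $2^{2^{n^{\Theta(k)}}}$. The question of [CMP] has a positive answer for all $k$, and the tower growth suggested in [EM] fails for every $k\ge4$. For $k=3$ we get
$$2^{2^{\Omega(n)}}\le N_3(n)\le 2^{2^{O(n\log n)}}.$$
Theorem 2 improves on the lower bound from [EM] when $k\ge7$. The exact exponent of $n$ for $k\ge4$ is not determined here.

**Theorem 3.** *For every $k\ge3$ and $t\ge1$ there is a set of $k+2t+1$ points that is not $k$-monotone interpolable, although all its proper subsets are.*

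To prove Theorem 1, we find a subset on which, after subtracting a polynomial, $f$ grows at a rate strictly between two consecutive powers of $x$. Passing to rapidly growing sequences is an idea from Bukh and Matoušek [BM]; see also [JT]. The main new point is that each reduction of the polynomial degree only raises the required number of points to a power $O(n)$, rather than exponentiating it.

## 2. Regular sets are interpolable

Let $\Pi_d$ be the space of polynomials of degree less than $d$, where $1\le d\le k$. For sets of reals, $A<B$ means that every element of $A$ is less than every element of $B$.

A nonnegative function $u$ *doubles* along a finite set $Z$ if $u(z')\ge2u(z)$ for all $z<z'$ in $Z$. It *halves* along $Z$ if $u(z')\le u(z)/2$ for all such pairs. A set $Z\subset(0,\infty)$ is *lacunary* if $x$ doubles along it. These properties pass to subsets. By *thinning*, that is, keeping every $s$th point, we can replace the factor $2$ by any constant while keeping a constant fraction of the points.

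A lacunary set $Z$ is **$d$-regular** for $f$ if there are $p\in\Pi_d$ and a *type* $\tau\in\{0,\dots,d\}$ such that $g=f-p$ satisfies:

- **(a)** if $\tau>0$, then $|g|/x^{\tau-1}$ doubles along $Z$;
- **(b)** if $\tau<d$, then $|g|/x^{\tau}$ halves along $Z$.

**Lemma 4.** *Every $k$-regular set of at least $Cn$ points contains $n$ points on which $f$ agrees with a function as in Theorem 1.*

*Proof.* If $g$ vanishes at $n$ points, use $p$. Otherwise, pigeonholing and thinning give $z_1<\dots<z_n$ on which $g$ has a constant nonzero sign, and on which lacunarity, (a) and (b) hold with a large constant $R\ge4$ in place of $2$.

Fix a nonzero smooth function $\beta\ge0$ supported in $[1/2,2]$, and put
$$\psi(x)=\int (x-t)_+^{k-1}\beta(t)\,dt.$$
Then $\psi^{(k)}=(k-1)!\,\beta$. Also, $\psi$ vanishes for $x\le1/2$ and equals a polynomial $\sum_{l<k}q_lx^l$ for $x\ge2$.

Let $\psi_\tau=\psi-\sum_{\tau\le l<k}q_lx^l$. Choose $\xi\in[1/2,2]$ with $\psi_\tau(\xi)\ne0$, and put $\varphi(x)=\psi_\tau(\xi x)/\psi_\tau(\xi)$. Then $\varphi(1)=1$, the derivative $\varphi^{(k)}$ does not change sign, and:

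- on $(0,1/4]$ we have $|\varphi(x)|\le Cx^\tau$, and $\varphi=0$ there if $\tau=k$;
- on $[4,\infty)$ we have $|\varphi(x)|\le Cx^{\tau-1}$, and $\varphi=0$ there if $\tau=0$.

We look for an interpolant
$$F(x)=p(x)+\sum_{l=1}^n c_l\,g(z_l)\,\varphi(x/z_l).$$
The equations $F(z_i)=f(z_i)$ read $(I+E)\mathbf c=\mathbf 1$, where $E_{ii}=0$ and
$$E_{il}=\frac{g(z_l)}{g(z_i)}\varphi(z_i/z_l)\qquad(i\ne l).$$
Using (a) for $l<i$ and (b) for $l>i$ gives $|E_{il}|\le CR^{-|i-l|}$. For large $R$, every absolute row sum of $E$ is at most $1/3$. The Neumann series then gives a solution with $|c_l-1|\le1/2$ for all $l$. Hence $F^{(k)}$ does not change sign.

The $c_l$ remain positive under a small change of the right-hand side. We may therefore interpolate $f-\delta x^k$ instead and add $\delta x^k$ back. For small $\delta\neq0$ of the appropriate sign, the resulting $k$th derivative has no zero. ∎

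## 3. Widths and graded sets

Fix $d$ and put $\Gamma=d2^d$. The *width* of a set $S$ of nodes is
$$w(S)=\min_{p\in\Pi_d}\max_{x\in S}|f(x)-p(x)|.$$
It is monotone under inclusion and invariant under the substitutions $x\mapsto\pm(x-a)$.

If $K$ is a lacunary $d$-set, $q\in\Pi_d$ and $0\le z\le\min K$, then
$$|q(z)|\le\Gamma\max_K|q|. \tag{1}$$
Indeed, every factor $|z-x_l|/|x_i-x_l|$ in Lagrange's formula is at most $2$.

If $K$ is a lacunary $(d+1)$-set, $z=\min K$, and $P\in\Pi_d$ interpolates $f$ on $K\setminus\{z\}$, then
$$w(K)\le|f(z)-P(z)|\le(1+\Gamma)w(K). \tag{2}$$
For the second inequality, apply (1) to the difference between $P$ and a best approximant on $K$.

**Inversion.** Put $X^*=\{1/x:x\in X\}$ and $f^*(1/x)=f(x)/x^{d-1}$. This operation preserves lacunarity and $\Pi_d$. It reverses the order of the nodes and the order of the coefficients of a polynomial. It preserves $d$-regularity, changing type $\tau$ to type $d-\tau$. Write $w^*(S)$ for the width of $S^*$ with respect to $f^*$.

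A lacunary set $Y$ is **graded** if
$$w(K)>2w(A)\quad\text{whenever } A,K\subset Y,\quad \emptyset\ne A<K,\quad |K|=d+1.$$
It is **cograded** if $Y^*$ is graded for $f^*$.

### 3.1 Finding graded sets

Given $m\ge2$, put $\delta=1/(2m^{d+1})$ and
$$\eta(B)=\min\{w(T):T\subset B,\ |T|\ge\delta|B|\}.$$
For every integer $Q\ge1$,
$$\text{there is }B'\subset B\text{ with }|B'|\ge\delta|B|/Q\text{ and }w(B')\le\eta(B)/Q. \tag{3}$$
To see this, take a minimizing $T$ and a best approximant $p$ on $T$. Cut $[-\eta(B),\eta(B)]$ into $Q$ equal intervals. Keep the points of $T$ at which $f-p$ lies in the most popular interval, and add the midpoint of that interval to $p$.

**Lemma 5.** *Let $B_1<\dots<B_m$ be nonempty sets, all of whose transversals are lacunary. Suppose that*
$$2(1+\Gamma)\,w(B_1\cup\dots\cup B_{b-1})<\eta(B_b)\qquad(2\le b\le m). \tag{4}$$
*Then a uniformly random transversal $y_b\in B_b$ is graded with probability greater than $1/2$.*

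*Proof.* Fix $b_0<\dots<b_d$. Condition on $y_{b_1},\dots,y_{b_d}$, and let $P\in\Pi_d$ interpolate $f$ at these points. By the definition of $\eta$, fewer than $\delta|B_{b_0}|$ points of $B_{b_0}$ satisfy $|f-P|<\eta(B_{b_0})$. So by (2),
$$w(\{y_{b_0},\dots,y_{b_d}\})\ge\eta(B_{b_0})/(1+\Gamma)$$
with probability greater than $1-\delta$. Take a union bound over the index tuples and apply (4). ∎

**Lemma 6.** *Every lacunary set of at least $m^{Cn}$ points contains a $d$-regular $n$-set, or an $m$-set that is both graded and cograded.*

*Proof.* Put $R=3\Gamma+2$, $Q=2R(1+\Gamma)$ and $\gamma=\delta/(2mQ)$. A *left step* replaces a set $S$ by a subset $S'$ with $|S'|\ge\gamma|S|$, for which there are $z\in S$ and $p\in\Pi_d$ with
$$z<\min S',\qquad |f(z)-p(z)|\ge R\max_{S'}|f-p|.$$
A *right step* is a left step for the inverted data.

Starting from the whole set, make steps until $2n$ have been made or none is possible. Since $\gamma\ge m^{-O(1)}$, we can choose $C$ so that all sets reached have at least $m+d$ points.

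*Suppose $2n$ steps were made.* By inversion, assume that $n$ of them are left steps. Let their data be $(S_i',z_i,p_i)$, in order, and put $h_i=\max_{S_i'}|f-p_i|$. Then $z_1<\dots<z_n$ lie to the left of the final set, and $z_{i+1}\in S_i'$.

Let $P\in\Pi_d$ interpolate $f$ at $d$ points of the final set. By (1), $|P-p_i|\le\Gamma h_i$ at each of $z_1,\dots,z_n$. Therefore
$$|(f-P)(z_i)|\ge(R-\Gamma)h_i=2(1+\Gamma)h_i\ge2|(f-P)(z_{i+1})|.$$
So $\{z_1,\dots,z_n\}$ is $d$-regular of type $0$.

*Suppose no step is possible from $S$.* Split $S$ into blocks $B_1<\dots<B_m$, each of size at least $|S|/(2m)$. For $b\ge2$, take $B'\subset B_b$ as in (3), and let $p$ be a best approximant on $B'$. We have $|B'|\ge\gamma|S|$. Since there is no left step, every $z$ in an earlier block satisfies
$$|f(z)-p(z)|<Rw(B')\le R\,\eta(B_b)/Q.$$
This gives (4). The same argument applies to the inverted blocks. By Lemma 5, some transversal is both graded and cograded. ∎

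### 3.2 Using graded sets

For a lacunary set $Y$ with $|Y|\ge d$, let $c(Y)$ be the constant coefficient of the polynomial in $\Pi_d$ interpolating $f$ at the first $d$ points of $Y$. Let $c^*(Y)$ be the coefficient of $x^{d-1}$ in the interpolant at the last $d$ points. Inversion exchanges these two numbers.

**Lemma 7.** *Let $d\ge2$ and let $Y$ be graded. Let $g=f-p$, where $p\in\Pi_d$ and $p(0)=c(Y)$.*

1. *If $|g|/x$ halves along a set $Z\subset Y$ with $|Z|\ge Cn$, then $|g|$ doubles along some $n$-subset of $Z$.*
2. *If $d=2$, $Y$ is also cograded, $p=c(Y)+c^*(Y)x$, and $|Y|\ge Cn$, then $|g|$ doubles along some $n$-subset of $Y$.*

*Proof.* Put $W(z)=w(Y\cap(0,z])$. Take any sequence $z_1<z_2<\cdots$ in $Y$. Gradedness, applied to $K=\{z_{i+1},\dots,z_{i+d+1}\}$, gives
$$W(z_{i+d+1})\ge2W(z_i),\qquad \max_{i<l\le i+d+1}|g(z_l)|\ge2W(z_i). \tag{5}$$
Suppose that, for some constants $a$ and $C_1$,
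$$|g(z_i)|\le C_1W(z_{i+a}) \tag{6}$$
whenever $z_{i+a}$ exists. Apply the first inequality of (5) a bounded number of times, and then the second. For every $i$, except boundedly many at the end, this gives an index $i'$ with $i<i'\le i+O(1)$ and $|g(z_{i'})|\ge2|g(z_i)|$. Greedy selection then produces the required subset. So it suffices to prove (6) in each case.

*Part 1.* Thin $Z$ to a sequence $z_1<z_2<\cdots$ along which $|g|/x$ falls by a factor of at least $2\Gamma$ at each step. Fix $i$ and let $A=Y\cap(0,z_{i+d-1}]$.

The set $A$ contains the first $d$ points of $Y$. By (1), the constant coefficient of a best approximant on $A$ is within $\Gamma w(A)$ of $c(Y)$. Hence there is $q\in\Pi_d$ with $q(0)=c(Y)$ and
$$|f-q|\le h:=(1+\Gamma)w(A)\quad\text{on }A.$$

Now $r=(q-p)/x$ lies in $\Pi_{d-1}$, and $|r-g/x|\le h/z_i$ at each of $z_i,\dots,z_{i+d-1}$. Apply (1), with $d-1$ in place of $d$, to $r$ and the nodes $z_{i+1},\dots,z_{i+d-1}$. This gives
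$$\frac{|g(z_i)|}{z_i}\le\frac h{z_i}+\Gamma\left(\frac h{z_i}+\frac{|g(z_i)|}{2\Gamma z_i}\right).$$
Thus $|g(z_i)|\le2(1+\Gamma)h$, which is (6) with $a=d-1$.

*Part 2.* Write $Y=\{y_1<\dots<y_m\}$. For $1<l<m$, let $s_l$ be the change of slope at $y_l$ of the piecewise linear interpolant, and let $K_l=\{y_{l-1},y_l,y_{l+1}\}$. The first linear piece has intercept $c(Y)$ and the last has slope $c^*(Y)$. Hence
$$g(y_i)=-\sum_l s_l\min(y_l,y_i).$$
By (2) and its inverted form, $w(K_l)=\Theta(|s_l|y_l)$ and $w^*(K_l)=\Theta(|s_l|)$. The hypotheses give $w(K_{l+3})\ge2w(K_l)$ and $w^*(K_{l+3})\le w^*(K_l)/2$. Summing geometric series, we obtain
$$|g(y_i)|\le\sum_{l\le i}|s_l|y_l+y_i\sum_{l>i}|s_l|
\le C\sum_{i-2\le l\le i+3}|s_l|y_l\le C_1W(y_{i+4}).$$
This is (6) with $a=4$. ∎

Inverting part 1 gives the following statement.

**Lemma 7′.** *Let $d\ge2$ and let $Y$ be cograded. Let $g=f-p$, where $p\in\Pi_d$ has $x^{d-1}$-coefficient $c^*(Y)$. If $|g|/x^{d-2}$ doubles along a set $Z\subset Y$ with $|Z|\ge Cn$, then $|g|/x^{d-1}$ halves along some $n$-subset of $Z$.*

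## 4. Proof of Theorem 1

### 4.1 Lacunary nodes

Let $T_d(n)$ be the least $M$ such that, for every $f$, every lacunary $M$-set contains a $d$-regular $n$-set.

**Proposition 8.** *We have $\log T_d(n)=O(n^{(d+1)/2})$ for odd $d$, and $\log T_d(n)=O(n^{d/2}\log n)$ for even $d$.*

*Proof.* For $d=1$ we have $w^*=w$, so no 4-set is both graded and cograded. Lemma 6 with $m=4$ gives $T_1(n)\le4^{Cn}$.

For $d=2$, take a graded and cograded set of size $Cn$. Lemma 7(2), followed by Lemma 7′, gives a 2-regular $n$-subset of type $1$. So Lemma 6 gives $T_2(n)\le n^{O(n)}$.

For $d\ge3$, it suffices to prove
$$T_d(n)\le T_{d-2}(C'n)^{Cn}$$
for a suitable constant $C'$. By Lemma 6, we need only find a $d$-regular $n$-set inside a graded and cograded set $Y$ of size $T_{d-2}(C'n)$.

Apply the definition of $T_{d-2}$ to
$$u=\frac{f-c(Y)-c^*(Y)x^{d-1}}{x}.$$
We get a set $Z\subset Y$ of size $C'n$ that is $(d-2)$-regular for $u$, with polynomial $q\in\Pi_{d-2}$ and type $\tau'$. Put
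$$p=c(Y)+xq+c^*(Y)x^{d-1},\qquad \tau=\tau'+1.$$
Then $g=f-p=x(u-q)$. Condition (a) holds for $g$ and $\tau$ if $\tau'>0$, and condition (b) holds if $\tau'<d-2$. Two cases remain.

- If $\tau'=0$, then (b) holds, and Lemma 7(1) supplies (a) on an $n$-subset.
- If $\tau'=d-2$, then (a) holds, and Lemma 7′ supplies (b) on an $n$-subset. ∎

### 4.2 Arbitrary nodes

From now on, widths are taken with $d=k$.

**Lemma 9.** *Let $M\ge n$, $m\ge2$ and $|X|\ge(Mm)^{Cm}$. Suppose that $f$ agrees with no member of $\Pi_k$ at $n$ points. Then, after some substitution $x\mapsto\pm(x-a)$, the set $X$ contains a lacunary $M$-set or a graded $m$-set.*

*Proof.* Assume that no such substitution produces a lacunary $M$-set.

Suppose $S\subset X$ lies strictly on one side of a point $a$. The distances from $a$ to the points of $S$ meet fewer than $2M$ intervals $[2^l,2^{l+1})$. Otherwise $M$ of these intervals would have indices of equal parity, giving a lacunary $M$-set. Halving the most popular interval, we find at least $|S|/(4M)$ points of $S$ whose diameter is at most half their distance from $a$.

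Put $S_1=X$ and $Q=3(1+\Gamma)$. For $t=1,\dots,2m$, proceed as follows. Split $S_t$ by a point outside $X$ into two parts, each of size at least $|S_t|/3$. The preceding observation gives subsets $U,V$ of the two parts, each of size at least $|S_t|/(12M)$ and diameter at most $\operatorname{dist}(U,V)/2$. Name them so that $\eta(U)\le\eta(V)$. Set $B_t=V$, and use (3) to choose $S_{t+1}\subset U$ with
$$|S_{t+1}|\ge\frac{\delta|S_t|}{12MQ},\qquad w(S_{t+1})\le\frac{\eta(B_t)}Q.$$
For large $C$ we have $(\delta/(12MQ))^{2m}|X|\ge n$. So the process can be completed, and $\delta|B_t|\ge n$ for all $t$. The hypothesis on $f$ now gives $\eta(B_t)>0$.

Choose $a\in S_{2m+1}$. Each $B_t$ lies on one side of $a$. If $t<t'$, $x\in B_t$ and $x'\in B_{t'}$, then $a,x'\in S_{t+1}$, and therefore
$$0<|x'-a|\le|x-a|/2.$$
Keep $m$ blocks on the same side of $a$, and use the distance from $a$ as the new coordinate. All their transversals are lacunary. The blocks that now precede $B_t$ are contained in $S_{t+1}$, so (4) holds. Lemma 5 gives a graded $m$-set. ∎

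*Proof of Theorem 1.* We may assume the hypothesis on $f$ in Lemma 9. The conclusion of the theorem is invariant under $x\mapsto\pm(x-a)$. By Lemma 4, it therefore suffices to find, after such a substitution, a $k$-regular set of size $n_1=Cn$.

Apply Lemma 9 with $M=T_k(n_1)$ and $m=T_{k-1}(C'n_1)$, where $C'$ is a large constant. A lacunary $M$-set contains the required subset by definition.

Otherwise we have a graded $m$-set $Y$. It contains a set of size $C'n_1$ that is $(k-1)$-regular for $(f-c(Y))/x$, say with polynomial $q$ and type $\tau'$. Put $p=c(Y)+xq$ and $\tau=\tau'+1$. Then $f-p$ satisfies (b), and it satisfies (a) if $\tau'>0$. If $\tau'=0$, Lemma 7(1) supplies (a) on an $n_1$-subset.

Thus $N=(Mm)^{Cm}$ points suffice. By Proposition 8,
$$\log\log N\le\log m+\log\log(Mm)+O(1)=O(E_k(n)).\qquad∎$$

## 5. Proof of Theorem 2

First, $\mathrm{ES}_{k+1}(2n)\ge\mathrm{ES}_k(n)$ for $n>k$. To see this, perturb an extremal set for $\mathrm{ES}_k(n)$ slightly, so that its $(k+1)$st divided differences are also nonzero. In a $(k+1)$st-order monotone $2n$-subset, the $k$th divided differences of consecutive tuples form a monotone sequence. So they have constant sign on some $n$ consecutive points. These points would be $k$th-order monotone, since it suffices to check consecutive tuples [EM, Lemma 2.5].

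We may therefore assume that
$$k=4L-1=2j+1,\qquad j=2L-1.$$
Note that $j$ is odd. We use a version of the product construction of [EM], interleaved with new operations at $L-1$ different frequencies.

### 5.1 The construction

A *configuration* $(X,F)$ consists of a finite set $X\subset\mathbb R$ and a smooth function $F$ on a neighbourhood of $X$. We require $[K]F\ne0$ for every nonempty multiset $K$ on $X$ with $|K|\le k+1$. Repeated nodes have their usual Hermite meaning, and sizes count multiplicity. After each operation below we add a tiny positive multiple of $e^x$. This ensures the requirement without changing any nonzero sign.

We use the following standard identity. If $K$ is split into groups $K_a$ with disjoint supports, then
$$[K]F=\sum_a[K_a](F/\omega_a),\qquad \omega_a(x)=\prod_{z\in K\setminus K_a}(x-z). \tag{7}$$
For distinct nodes this is immediate from the explicit formula for divided differences. The general case follows by continuity.

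Let $G_i$ be the function equal to $(x-a)^i$ near each $a\in X$. Suppose $a$ has multiplicity $\mu$ in $K$. By (7), its contribution to $[K]G_i$ is as follows.

- **(G0)** If $\mu\le i$, the contribution is zero.
- **(G1)** If $\mu=i+1$, it is $1/\omega_a(a)$. Its sign is $(-1)^r$, where $r$ elements of $K$ lie to the right of $a$.
- **(G2)** If $\mu=i+2$, it is $\omega_a(a)^{-1}\sum_{z\in K\setminus K_a}(z-a)^{-1}$. If there are $t\ge1$ other elements, all on one side of $a$, its sign is $-\vartheta^{t-1}$. Here $\vartheta=1$ for the left side and $\vartheta=-1$ for the right side.

**Operation $O_0$.** Put $X'=X+\varepsilon X$. For $a\in X$ and $s$ near $X$, put
$$F'(a+\varepsilon s)=F(a+\varepsilon s)+\Lambda(\varepsilon s)^j+\varepsilon^{j+3/2}F(s).$$
We choose $\Lambda$ large and then $\varepsilon>0$ small. In particular $|X'|=|X|^2$.

Let $K$ be a multiset on $X'$. Its *clusters* are its nonempty parts $K_a$ in the sets $a+\varepsilon X$. Write $K_a^\flat=(K_a-a)/\varepsilon$, and let $\pi K$ be the multiset in which $a$ has multiplicity $|K_a|$. By (7), as $\varepsilon\to0$,
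$$[K]F'=[\pi K](F+\Lambda G_j)+o(1)+\sum_a\varepsilon^{j+5/2-|K_a|}\left(\frac{[K_a^\flat]F}{\prod_{b\ne a}(a-b)^{|K_b|}}+o(1)\right).$$
So we can choose the parameters to make the following hold whenever $|K|\le k+1=2j+2$.

- **(P0)** If all clusters have size at most $j$, then $\operatorname{sgn}[K]F'=\operatorname{sgn}[\pi K]F$.
- **(P1)** If all clusters have size at most $j+2$ and $[\pi K]G_j\ne0$, then $\operatorname{sgn}[K]F'=\operatorname{sgn}[\pi K]G_j$.
- **(P2)** If $|K_a|\ge j+3$ and $r$ elements of $K$ lie to the right of $K_a$, then $\operatorname{sgn}[K]F'=(-1)^r\operatorname{sgn}[K_a^\flat]F$.

**Operation $O_\ell$, for $1\le\ell<L$.** Keep $X$, and put
$$F'=F+(-1)^{\ell+1}\Lambda\,(G_{j-2\ell}+x^{j+2\ell}).$$
Take $\Lambda$ so large that, for $|K|\le k+1$, the added term determines the sign of $[K]F'$ whenever its contribution is nonzero.

For an integer $\nu\ge1$, define words in these operations by
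$$\mathcal W_0=O_0,\qquad \mathcal W_\ell=(\mathcal W_{\ell-1})^\nu O_\ell\quad(1\le\ell<L),\qquad \mathcal W=(\mathcal W_{L-1})^\nu.$$
Apply the letters of $\mathcal W$, from right to left, to the configuration $(\{0,1\},e^x)$. The letter $O_0$ occurs $\nu^L$ times, so the result has $2^{2^{\nu^L}}$ points. It remains to show that its $k$th-order monotone subsets have size $O(\nu)$.

### 5.2 Undoing the operations

Take a $k$th-order monotone subset, with sign $\sigma\in\{\pm1\}$. We undo the operations one at a time, reading $\mathcal W$ from left to right. The sign $\sigma$ stays fixed.

On the current configuration $(X,F)$ we maintain a multiset $Z$ with multiplicities at most $j$, an integer $0\le e\le j-1$, and a sign $\theta$, such that
$$\operatorname{sgn}[K]F=\sigma\theta^{v}\quad\text{for all }K\subset Z\text{ with }|K|=k+1-v,\quad 0\le v\le e. \tag{8}$$
All these $K$ have size at least $j+3$. Initially $Z$ is the given subset and $e=0$. We stop as soon as $|Z|<(k+2)^2$. This happens at the latest at the two-point configuration. Some steps will be called *critical*.

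**Undoing $O_0$, case A: every cluster of $Z$ has size at most $j+1$.**

There are at least $k+2$ clusters. Suppose one has size $j+1$. Complete it to a $(k+1)$-tuple with single elements from $j+1$ other clusters. By (P1) and (G1), the sign is $(-1)^r$, where $r$ of the added elements lie to its right. If there were clusters on both sides, both parities of $r$ would occur. Hence this cluster is the first or the last, and $\sigma=+1$. Call the step critical if such a cluster exists.

Replace $Z$ by $\pi Z$, with multiplicities truncated to $j$. At most two elements are lost. By (P0), property (8) persists with the same $e$ and $\theta$.

**Undoing $O_0$, case B: some cluster $Z_a$ has size at least $j+2$.**

Suppose $j+1$ elements of $Z$ lie on one side of $Z_a$. Together with $j+1$ elements of $Z_a$ they form a positive tuple, because every nonzero contribution in (G1) is positive. But $j$ of them, together with $j+2$ elements of $Z_a$, form a negative tuple by (G2). This is impossible, so each side has at most $j$ elements.

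Replace $Z$ by $Z_a^\flat$, losing at most $2j$ elements. If nothing is lost, (8) persists by (P2).

Otherwise choose a side with the most elements. Let their number be $t\ge1$, and let $\vartheta$ be the sign of that side as in (G2). If $e\ge1$, compare a $k$-tuple in $Z_a$ with the same tuple plus one element from that side. By (8) and (P2), $\theta=\vartheta$. If $e=0$, we are free to set $\theta=\vartheta$.

The new multiset satisfies (8) with
$$e'=\min(e+t,\ j-1).$$
Indeed, given $K\subset Z_a$ of size $k+1-v$ with $v\le e'$, add $\min(v,t)$ elements from the chosen side. Then apply the old (8) and (P2).

Call this step critical if $e+t\ge j$. In that case, take $j+2$ elements of $Z_a$ and the $t$ elements on the chosen side. Their sign is $\sigma\vartheta^{j-t}$ by (8), and $-\vartheta^{t-1}$ by (P1) and (G2). Since $j$ is odd, $\sigma=-1$.

**Undoing $O_\ell$, for $\ell\ge1$.**

Put $i=j-2\ell$, which is odd and positive. The multiset $Z$ has at least $k+2$ distinct points. Since $j+2\ell<k$, the monomial $x^{j+2\ell}$ does not affect $(k+1)$-tuples.

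Suppose a point has multiplicity at least $i+1$. Complete $i+1$ copies of it with $k-i$ distinct other points. As in case A, (G1) shows that the point is the first or the last, and that $\sigma=(-1)^{\ell+1}$. Its multiplicity cannot be $i+2$ or more, since (G2), with $k-i-1$ distinct other points, would give the opposite sign.

Suppose $e\ge i+1$. Apply (8), with the even number $v=i+1$, to $k-i=j+2\ell+1$ distinct points. On these points the divided difference of $G_i$ is $0$, and that of $x^{j+2\ell}$ is $1$. Again $\sigma=(-1)^{\ell+1}$.

Let $\Phi$ denote the maximum of $e$ and all multiplicities in $Z$. Call the step critical if $\Phi>i$. We have shown that this forces $\sigma=(-1)^{\ell+1}$.

Now truncate $e$ and all multiplicities to $i$, losing at most two elements. Every $K$ in the new condition (8) has size at least $j+2\ell+2$ and multiplicities at most $i$. The term added by $O_\ell$ contributes zero to such a $K$, so (8) persists.

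### 5.3 Counting the losses

Call the undoing of $O_\ell$ a *step of level $\ell$*. For $\ell\le L-2$, the first letter of higher level after an occurrence of $O_\ell$ in $\mathcal W$ is $O_{\ell+1}$. Fewer than $\nu$ further letters $O_\ell$ come before it.

**Claim.** *After a critical step of level $\ell\le L-2$, the process stops before it makes the next step of level $\ell+1$.*

*Proof.* Suppose otherwise. There are three possibilities.

*The critical step is of case A.* Then $\sigma=+1$, and the step leaves a point of multiplicity $j$. Such a point is still present after each subsequent step of level $0$, because discarding it in case B would give $t=j$ and force $\sigma=-1$. But at level $1$, multiplicity $j=i+2$ is impossible.

*The critical step is of case B.* Then $\sigma=-1$, and the step leaves $e=j-1$. Steps of level $0$ do not decrease $e$. So the next step of level $1$ is critical and forces $\sigma=+1$.

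*The critical step has level $\ell\ge1$.* Then $\sigma=(-1)^{\ell+1}$, and afterwards $\Phi\ge j-2\ell$. Steps of level at most $\ell$ preserve this inequality. Their truncation thresholds are at least $j-2\ell$, and discarding a point of multiplicity $\mu$ in case B gives $e'\ge\min(\mu,j-1)$. So the next step of level $\ell+1$ is critical and forces $\sigma=(-1)^{\ell+2}$.

Each case is a contradiction. ∎

The letter $O_{L-1}$ occurs only $\nu$ times. Together with the claim, this bounds the number of critical steps by $L\nu$.

A noncritical step that loses elements is of case B and increases $e$. Only critical steps can decrease $e$. Hence at most $j(L\nu+1)$ noncritical steps lose elements.

Every step loses at most $2j$ elements, and fewer than $(k+2)^2$ remain at the end. So the original subset had $O(\nu)$ points. Thus $\mathrm{ES}_k(C\nu)>2^{2^{\nu^L}}$, which proves Theorem 2. ∎

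## 6. Proof of Theorem 3

For nodes $X=\{x_1<\dots<x_{r+k}\}$, let $\mathcal S(X)$ be the $r$-dimensional space spanned by the B-splines
$$M_l(u)=k\,[x_l,\dots,x_{l+k}](\,\cdot-u)_+^{k-1},\qquad 1\le l\le r.$$
Each $M_l$ is supported on $[x_l,x_{l+k}]$ and has integral $1$. We use two known results.

- **Interpolability criterion** ([KS, Corollary 6.5]; see [CMP, Lemma 2.2]). The data $(X,f)$ are $k$-monotone interpolable if and only if $\sum_l a_l[x_l,\dots,x_{l+k}]f\ge0$ whenever $\sum_l a_lM_l\ge0$.
- **Schoenberg–Whitney theorem with multiplicities** ([KZ]; see [S, Chapter 4]). Let $u_1\le\dots\le u_r$ satisfy $x_l<u_l<x_{l+k}$ for all $l$. Suppose that no value occurs more than $k$ times and no repeated value is a node. Then the only member of $\mathcal S(X)$ vanishing at all the $u_l$, counted with multiplicity, is $0$.

Take $X=\{1,\dots,k+2t+1\}$ and $\xi_i=2i+3/2$ for $1\le i\le t$. Since $\dim\mathcal S(X)=2t+1$, some nonzero $s_0\in\mathcal S(X)$ vanishes to order at least two at each $\xi_i$.

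Suppose $s_0$ had one more zero in $(1,k+2t+1)$, counted with multiplicity. List the resulting $2t+1$ zeros in order. The copies of $\xi_i$ occupy positions among $2i-1,2i,2i+1$, and a new zero preceded by exactly $i$ of the $\xi$'s occupies position $2i+1$. Since $k\ge3$, the list satisfies $l<u_l<l+k$ for all $l$, a contradiction. Thus $s_0$ never changes sign, and we may assume $s_0\ge0$.

Now let $X'=\{x'_1<x'_2<\cdots\}$ be obtained by deleting one node. Then $\dim\mathcal S(X')=2t$ and
$$x'_{2i}\le2i+1<\xi_i<2i-1+k\le x'_{2i-1+k}.$$
A nonnegative $s\in\mathcal S(X')$ vanishing at every $\xi_i$ has double zeros there, so it is $0$ by the Schoenberg–Whitney theorem. By compactness, there is $\delta>0$ such that
$$\sum_i s(\xi_i)\ge\delta\int s$$
for every such $X'$ and every nonnegative $s\in\mathcal S(X')$.

Define
$$f(x)=k\sum_{i=1}^t(x-\xi_i)_+^{k-1}-\delta x^k.$$
For any node set and any $s=\sum_l a_lM_l$, the sum in the interpolability criterion equals $\sum_i s(\xi_i)-\delta\int s$. This is negative for $s_0$, and nonnegative for every nonnegative $s\in\mathcal S(X')$. Hence $(X,f)$ is not $k$-monotone interpolable, but every proper subset is. ∎
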